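\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{Ass}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ul}{\mathrm{ul}}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\begin{document}

\title[Quadratic conservation laws with an umbilic point]{Global solutions to quadratic conservation laws with an umbilic point in Schaeffer--Shearer Cases I and II}
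\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $2\times2$ hyperbolic conservation laws with a quadratic flux and an isolated umbilic point. Schaeffer and Shearer divided these systems into four cases. The existence theory for large data relies on bounded invariant regions and does not reach Cases I and II, which are the ones arising in three-phase flow. We prove that every system in these two cases has a global entropy solution for all initial data which are uniformly locally in $L^p$ for some $p>1$, in particular for all bounded data. The solution is a strong limit of viscous approximations. The result extends to a family of systems with arbitrarily many equations. The proof uses explicit convex entropies built from a conformal map onto a strip with slits. They give a higher integrability estimate which replaces the maximum principle. They also turn Tartar's commutation relation into a statement about a harmonic function, so that the Young measure is reduced by analytic continuation, without genuine nonlinearity.
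\end{abstract}

\maketitle

\section{Introduction}

Conservation laws whose characteristic speeds coincide at an isolated state, called an umbilic point, appear in three-phase flow in porous media \cite{SS}, in anisotropic elasticity \cite{DN} and in fluctuating hydrodynamics \cite{Roy}. Near such a state the dynamics is governed by the quadratic part of the flux. In 1987, Schaeffer and Shearer \cite{SS} reduced the nondegenerate hyperbolic quadratic systems of two equations to the normal form
\begin{equation}\label{eq:SS}
\begin{split}
\partial_t u+\tfrac12\,\partial_x(a u^2+2b\,uv+v^2)&=0,\\
\partial_t v+\tfrac12\,\partial_x(b u^2+2uv)&=0,
\end{split}
\qquad\qquad a\neq 1+b^2,
\end{equation}
which we abbreviate as $\partial_tU+\partial_xG(U)=0$ with $U=(u,v)$. They found four types of behaviour. The first two are
$$
\text{Case I: }\ a<\tfrac34 b^2,\qquad\qquad \text{Case II: }\ \tfrac34b^2<a<1+b^2,
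$$
while Cases III and IV lie in the region $a>1+b^2$. The umbilic points of the standard models of three-phase flow belong to Cases I and II \cite[Appendix]{SS}. The simplest example is $a=-1$, $b=0$. With $z=u+\ii v$, it is the complex Burgers equation
\begin{equation}\label{eq:cB}
\partial_t z-\tfrac12\,\partial_x(\bar z^2)=0,
\end{equation}
which describes shear waves along a threefold acoustic axis of a crystal \cite{DN}.

In this paper we solve the Cauchy problem for \eqref{eq:SS} in Cases I and II. We assume no symmetry of the flux and no restriction on the size, the variation or the range of the data. We start from the parabolic system
\begin{equation}\label{eq:SSvisc}
\partial_tU_\eps+\partial_xG(U_\eps)=\eps\,\partial_x^2U_\eps
\end{equation}
and let $\eps\to0$ by the compensated compactness method of Murat, Tartar and DiPerna \cite{Mu78,Ta,DiP}. The earlier results closest to ours are the following.
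\begin{itemize}
\item The Riemann problem for \eqref{eq:SS} has been studied in all four cases; see \cite{SSMP,IMPT,IT}.
\item Global solutions with large bounded data were constructed by Kan \cite{Kan} for $a=3$, $b=0$, which is in Case IV. See \cite{Ru,Lu} for related results, and \cite{Zh} for $L^4$ data for the same system.
\item Chen and Kan \cite{CK1,CK2} developed a compactness framework for systems with an umbilic point, based on a singular Euler--Poisson--Darboux equation, and applied it to canonical classes of quadratic systems. It concerns uniformly bounded sequences. It therefore gives existence when invariant regions \cite{CCS} supply such a bound, as they do in Cases III and IV.
\item Frid and Santos \cite{FS} treated the systems $\partial_tz-\partial_x(\bar z^{\alpha})=0$ with $1<\alpha<2$, whose geometry resembles that of \eqref{eq:cB}.
\end{itemize}
To our knowledge, existence for general data has remained open in Cases I and II, even for \eqref{eq:cB}. There are two obstacles. First, the convex regions bounded by rarefaction curves are unbounded, so they give no $L^\infty$ estimate. The energy controls the flux only in $L^1$, which does not exclude concentrations. Second, strict hyperbolicity fails at the origin and genuine nonlinearity fails along rays, so the classical reduction theorems do not exclude oscillations.

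We handle both obstacles in different coordinates. Fix $N\ge2$ and weights $\mu_1,\dots,\mu_N$, and put
$$
E=\Big\{y\in\R^N:\sum_j\mu_jy_j=0\Big\},\qquad (y,\xi)=\sum_j\mu_jy_j\xi_j,\qquad |y|^2=(y,y).
$$
We consider the system of $N-1$ conservation laws for $y(t,x)\in E$
\begin{equation}\label{eq:N}
\partial_ty+\partial_xF(y)=0,\qquad F(y)_j=\tfrac12\big(y_j^2-|y|^2\big),
\end{equation}
together with its regularization
\begin{equation}\label{eq:Nvisc}
\partial_ty+\partial_xF(y)=\eps\,\partial_x^2y,\qquad \eps\in(0,1].
\end{equation}
The following condition is in force throughout.

\begin{Ass}\label{ass}
The weights are positive, $\sum_j\mu_j=1$, and
$$
\mu(I):=\sum_{j\in I}\mu_j\neq\tfrac12\qquad\text{for every }I\subset\{1,\dots,N\}.
$$
\end{Ass}

We show in Lemma \ref{lem:normal} that every system of Case I or II is linearly equivalent to \eqref{eq:N} with $N=3$ and weights satisfying Assumption \ref{ass}.

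An entropy pair for \eqref{eq:N} is a pair $(\eta,q)$ of $C^1$ functions on $E$ with $Dq=D\eta\,DF$. We use the following notion of solution, and the same one for \eqref{eq:SS}.

\begin{Def}\label{def}
A function $y\in L^3_{\loc}([0,\infty)\times\R;E)$ is an entropy solution of \eqref{eq:N} with initial condition $y^0\in L^1_{\loc}(\R;E)$ if
\begin{equation}\label{eq:entropy}
\int_0^\infty\!\!\int_\R\big(\eta(y)\,\partial_t\varphi+q(y)\,\partial_x\varphi\big)\diff x\diff t+\int_\R\eta(y^0)\,\varphi(0,x)\diff x\ge0
\end{equation}
for all entropy pairs with $\eta\in C^2$ convex and $D\eta$ bounded, and all nonnegative $\varphi\in C_c^\infty([0,\infty)\times\R)$. If $\varphi(0,\cdot)=0$, we require \eqref{eq:entropy} also when $D\eta$ has linear growth.
\end{Def}

Linear entropies give the usual weak formulation, and the second requirement covers the energy $\frac12|y|^2$. Let $L^p_{\ul}$ be the space with norm $\sup_{z\in\R}\|f\|_{L^p(z,z+1)}$. We call a function of $x$ \emph{regular} if it is smooth and either compactly supported or periodic. Our main result is the following.

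\begin{thm}\label{thm:main}
Let $a<1+b^2$, $a\neq\frac34b^2$ and $p\in(1,2)$. For every $U^0\in L^p_{\ul}$, system \eqref{eq:SS} has a global entropy solution $U$ with initial condition $U^0$. More precisely, let $U_\eps$ solve \eqref{eq:SSvisc} with regular data which are bounded in $L^p_{\ul}$ and converge to $U^0$ in $L^1_{\loc}$. Then every sequence $\eps\to0$ has a subsequence such that
\begin{itemize}
\item $U_\eps\to U$ a.e. and strongly in $L^\sigma_{\loc}([0,\infty)\times\R)$ for all $\sigma<2p+1$,
\item $U$ is an entropy solution and $U\in L^\infty(0,T;L^p_{\ul})$ for all $T>0$.
\end{itemize}
\end{thm}

Bounded data belong to $L^p_{\ul}$ for all $p$, and for them we obtain a solution in $L^\sigma_{\loc}$ for every $\sigma<5$. Theorem \ref{thm:main} is a special case of the next result, in which compactness does not require convergence of the data.

\begin{thm}\label{thm:N}
Let Assumption \ref{ass} hold and $p\in(1,2)$. Let $y_n$ solve \eqref{eq:Nvisc} with $\eps=\eps_n\to0$ and regular data $y_n^0$ bounded in $L^p_{\ul}$. Then a subsequence converges a.e. and in $L^\sigma_{\loc}([0,\infty)\times\R)$ for all $\sigma<2p+1$. Its limit $y$ belongs to $L^\infty(0,T;L^p_{\ul})$ for all $T>0$. If $y_n^0\to y^0$ in $L^1_{\loc}$, then $y$ is an entropy solution of \eqref{eq:N} with initial condition $y^0$.
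\end{thm}

The scaling argument of Chen and Frid \cite{CF} then determines the long time behaviour of periodic solutions.

\begin{cor}\label{cor}
Let $y^0\in L^2_{\loc}$ be $1$-periodic with mean $m$, and let $y$ be obtained in Theorem \ref{thm:N} from mollifications of $y^0$. Then $\|y(t)-m\|_{L^2(0,1)}\to0$ as $t\to\infty$ outside a null set. The same holds for \eqref{eq:SS} in Cases I and II.
\end{cor}

\begin{rem}
The condition $\mu(I)\ne\frac12$ is necessary for Theorem \ref{thm:N}. If $\mu(I)=\frac12$, let $\xi_j=1$ for $j\in I$ and $\xi_j=-1$ otherwise. Then $F$ vanishes on $\R\xi$, so $y_n=e^{-t/n}\sin(nx)\,\xi$ solves \eqref{eq:Nvisc} with $\eps=n^{-3}$. This sequence has no strongly convergent subsequence. For \eqref{eq:SS}, the excluded situation is the curve $a=\frac34b^2$ separating Cases I and II. We do not claim that our solutions are bounded or unique, and we treat only the identity viscosity matrix.
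\end{rem}

\noindent{\bf Notation.} Positive constants $C$ and $c$ may depend on the weights, the exponents and fixed test functions, but never on $\eps$. We write $\HH$ for the open upper half-plane and
$$
\St=\{\ell=r+\ii\theta:\ r\in\R,\ 0<\theta<\pi\}.
$$
The letters $r$ and $\theta$ always denote the real and imaginary parts of $\ell$, and $\diff\ell=\diff r\diff\theta$. On $\overline\HH\setminus\{0\}$ we use the logarithm with argument in $[0,\pi]$. For two pairs $P=(\eta,q)$ and $\widetilde P=(\widetilde\eta,\widetilde q)$ we set
$$
P\wedge\widetilde P=q\,\widetilde\eta-\eta\,\widetilde q.
$$

\noindent{\bf Structure of the paper.} Section \ref{sec:sketch} outlines the argument. In Section \ref{sec:est} we construct the entropies and prove the a priori estimates. Section \ref{sec:YM} derives the commutation relation. In Section \ref{sec:supp} we reduce the Young measure and prove the results stated above.

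\section{Sketch of the proof}\label{sec:sketch}

To a state $y\in E$ we attach the function
\begin{equation}\label{eq:W}
W_y(k)=\sum_j\mu_j\log(k-y_j).
\end{equation}
It maps $\HH$ conformally onto $\St$ with finitely many horizontal half-lines removed. The heights of these slits belong to a finite set determined by the weights, while their tips move with $y$. Such maps are well known from the reductions of the Benney equations. There, the tips are Riemann invariants and the inverse map $\kappa=W_y^{-1}$ generates conservation laws for smooth solutions; see Gibbons and Tsarev \cite{GT} and also \cite{GLR}. In our setting these laws have density $\beta=\IM\kappa$ and flux $\gamma=\frac12\IM\kappa^2$.

The first observation is that a primitive of $\beta$ with respect to $r$ is a \emph{convex} function of $y$ with bounded gradient. We thus have a two-parameter family of entropies whose dissipation has a sign. Their superpositions include the pairs
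$$
\int_J\prod_j|\lambda-y_j|^{s\mu_j}\,(1,\lambda)\diff\lambda,\qquad 0<s<1,
$$
where $J$ is a gap between consecutive components of $y$. A suitable combination of wedge products of such pairs, with two exponents $s'<s$, is bounded below by $c\,|y|^{3+s+s'}$. An interaction functional turns this into a local space-time estimate, which excludes concentrations.

To exclude oscillations, let $\nu$ be the Young measure and denote averages by a bar. The entropy $\beta(\ell)$ vanishes when $\ell$ lies on a slit, whereas $\Delta_\ell\beta$ is supported on the slits. This provides entropies with disjoint supports, which we use as Serre \cite{Se} uses his entropies of east and west type. If the tip of the slit at height $\vartheta$ is not $\nu$-a.e. constant, we find a number $c_*$ such that $\overline\gamma-c_*\overline\beta$ is harmonic near a half-line at that height and vanishes on a segment of it. It then vanishes on the whole half-line. But its leading term as $r\to\infty$ is $\frac12e^{2r}\sin2\vartheta$, and Assumption \ref{ass} says precisely that $\vartheta\ne\frac\pi2$. Hence all states seen by $\nu$ have the same conformal map. This leaves finitely many possibilities, which differ in the ordering of the components. A second application of the same argument shows that only one occurs.

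\section{Entropies and a priori estimates}\label{sec:est}

\subsection{The conformal map}

For a nonempty proper subset $I\subset\{1,\dots,N\}$ we put $\theta_I=\pi\mu(I)$ and
$$
J_I(y)=\Big\{\lambda\in\R:\ \max_{j\notin I}y_j<\lambda<\min_{j\in I}y_j\Big\}.
$$
Let $\Theta\subset(0,\pi)\setminus\{\frac\pi2\}$ be the finite set of all $\theta_I$. For fixed $y$, the sets $I$ with $J_I(y)\neq\emptyset$ are nested. Therefore, given $\vartheta\in\Theta$, at most one $I$ with $\theta_I=\vartheta$ has $J_I(y)\ne\emptyset$. We call this interval $J_\vartheta(y)$, and set $J_\vartheta(y)=\emptyset$ if there is none. For $\lambda\in J_\vartheta(y)$,
$$
W_y(\lambda)=\Lambda_y(\lambda)+\ii\vartheta,\qquad \Lambda_y(\lambda):=\sum_j\mu_j\log|\lambda-y_j|,
$$
and $\Lambda_y\to-\infty$ at both ends of $J_\vartheta(y)$. Define
$$
R_\vartheta(y)=\sup_{J_\vartheta(y)}\Lambda_y\in[-\infty,\infty),\qquad
\Omega_y=\St\setminus\bigcup_{\vartheta\in\Theta}\{r+\ii\vartheta:\ r\le R_\vartheta(y)\}.
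$$
The set $\Omega_y$ is open and connected. The removed slits consist exactly of the points of $\St$ of the form $W_y(\lambda)$ with $\lambda$ real.

\begin{lem}\label{lem:map}
The function $W_y$ maps $\HH$ conformally onto $\Omega_y$. Its inverse $\kappa=\kappa(\ell;y)$ is real analytic on the open set $\{(\ell,y):\ell\in\Omega_y\}$, and
\begin{equation}\label{eq:arg}
|\arg(\kappa-y_j)-\theta|\le C\min(1,|y|e^{-r}).
\end{equation}
The functions $\beta=\IM\kappa$ and $\gamma=\frac12\IM\kappa^2$, extended by zero to $\ell\in\St\setminus\Omega_y$, are continuous on $\St\times E$ and satisfy
\begin{gather}
0\le\beta\le e^r,\qquad |\gamma|\le e^r(e^r+C|y|),\label{eq:bounds}\\
|\beta-e^r\sin\theta|\le C|y|,\qquad \big|\gamma-\tfrac12e^{2r}\sin2\theta\big|\le C|y|\,(e^r+|y|).\label{eq:asympt}
\end{gather}
\end{lem}

\begin{proof}
Clearly $W_y(\HH)\subset\St$, and $\IM W_y'<0$ in $\HH$. Integrating $W_y'$ along a segment, we see that $W_y(k_1)\neq W_y(k_2)$ for distinct $k_1\in\HH$ and $k_2\in\overline\HH\setminus\{y_1,\dots,y_N\}$. Thus $W_y$ is injective on $\HH$ and $W_y(\HH)$ is an open subset of $\Omega_y$.

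Suppose that $y^n\to y$, $k_n\in\HH$ and $W_{y^n}(k_n)\to\ell\in\St$. The real part shows that $\{k_n\}$ is bounded and does not accumulate at any $y_j$. Every limit point $k$ therefore satisfies $W_y(k)=\ell$. It lies in $\HH$ if $\ell\in\Omega_y$, and in $\R$ otherwise. The first alternative shows that $W_y(\HH)$ is closed in $\Omega_y$, hence equal to it. The second shows that $\beta$ and $\gamma$ are continuous at points with $\ell\notin\Omega_y$. Openness and analyticity follow from the implicit function theorem.

Let $L=\max_j|y_j|\le C|y|$ and $\ell\in\Omega_y$. Since $e^r=\prod_j|\kappa-y_j|^{\mu_j}$, we have $\beta\le e^r$ and $\big||\kappa|-e^r\big|\le L$. This gives \eqref{eq:bounds}. If $e^r\le3L$, then $|\kappa-e^\ell|\le7L$ and \eqref{eq:arg} is trivial. If $e^r>3L$, then $|\kappa|\ge\frac23e^r\ge2L$ and
$$
\log(\kappa-y_j)=\log\kappa+O(Le^{-r}),\qquad\text{hence}\qquad \ell=\log\kappa+O(Le^{-r}).
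$$
We again obtain \eqref{eq:arg} and $|\kappa-e^\ell|\le CL$. The last bound implies \eqref{eq:asympt} in $\Omega_y$. On the slits, \eqref{eq:asympt} holds because $e^r\le2L$ there.
\end{proof}

\subsection{A family of convex entropies}

Let $\St_*=\{\ell\in\St:\theta\notin\Theta\}$. A point of $\St_*$ belongs to $\Omega_y$ for every $y\in E$. We introduce
\begin{align*}
\mathcal A(k,\ell,y)&=k\ell-\sum_j\mu_j(k-y_j)\log(k-y_j)+k-e^\ell,\\
\mathcal Q(k,\ell,y)&=\tfrac12(k^2-|y|^2)\,\ell-\tfrac12\sum_j\mu_j(k^2-y_j^2)\log(k-y_j)+\tfrac14(k^2-|y|^2-e^{2\ell}),
\end{align*}
and for $\ell\in\St_*$ we define $P_\ell=(\eta_\ell,q_\ell)$ by
$$
\eta_\ell(y)=\IM\mathcal A(\kappa(\ell;y),\ell,y),\qquad q_\ell(y)=\IM\mathcal Q(\kappa(\ell;y),\ell,y).
$$
These functions are real analytic on $\St_*\times E$. In particular, they are smooth at the umbilic point.

\begin{proposition}\label{prop:convex}
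For every $\ell\in\St_*$, $P_\ell$ is an entropy pair with the following properties:
\begin{enumerate}[label=(E\arabic*)]
\item\label{E:convex} $D^2\eta_\ell(y)$ is positive definite on $E$ for every $y\in E$,
\item\label{E:deriv} $\partial_r\eta_\ell=\beta-e^r\sin\theta$ and $\partial_rq_\ell=\gamma-\frac12e^{2r}\sin2\theta$,
\item\label{E:bounds} $|D\eta_\ell|\le C\omega$, $0\le\eta_\ell\le C|y|\,\omega$ and $|q_\ell|\le C|y|^2\omega$, where $\omega=\min(1,|y|e^{-r})$ and $C$ does not depend on $\ell$,
\item\label{E:scal} $\eta_{\ell+\log\tau}(\tau y)=\tau\,\eta_\ell(y)$ for $\tau>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Using $\sum_j\mu_j=1$ and $\sum_j\mu_jy_j=0$, we compute
$$
\partial_k\mathcal A=\ell-W_y(k),\qquad \partial_k\mathcal Q=k\,(\ell-W_y(k)).
$$
Both vanish at $k=\kappa$, so first derivatives in $\ell$ and $y$ may be taken with $k$ frozen. Since $\partial_\ell\mathcal A=k-e^\ell$ and $\partial_\ell\mathcal Q=\frac12(k^2-|y|^2-e^{2\ell})$, we get \ref{E:deriv}. For $\xi\in E$ we get
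\begin{equation}\label{eq:Deta}
\begin{split}
D\eta_\ell\,\xi&=\IM\sum_j\mu_j\xi_j\log(\kappa-y_j),\\
Dq_\ell\,\xi&=\IM\Big(\sum_j\mu_jy_j\xi_j\log(\kappa-y_j)-(y,\xi)\,\ell\Big).
\end{split}
\end{equation}
As $(DF(y)\xi)_j=y_j\xi_j-(y,\xi)$ and $\ell=W_y(\kappa)$, this shows that $Dq_\ell=D\eta_\ell\,DF$.

Let $\delta\in\mathbb C$ be the derivative of $\kappa$ in the direction $\xi$. Differentiating $W_y(\kappa)=\ell$ gives
\begin{equation}\label{eq:delta}
\sum_j\mu_j\frac{\delta-\xi_j}{\kappa-y_j}=0.
\end{equation}
We differentiate the first line of \eqref{eq:Deta} and subtract \eqref{eq:delta} multiplied by $\bar\delta$:
$$
D^2\eta_\ell(\xi,\xi)=\IM\sum_j\mu_j\frac{(\xi_j-\bar\delta)(\delta-\xi_j)}{\kappa-y_j}
=\beta\sum_j\mu_j\frac{|\delta-\xi_j|^2}{|\kappa-y_j|^2}.
$$
This vanishes only if all $\xi_j$ are equal, that is, if $\xi=0$. Thus \ref{E:convex} holds.

At $y=0$ we have $\kappa=e^\ell$, so $P_\ell(0)=0$. By \eqref{eq:Deta}, $D\eta_\ell\,\xi=\sum_j\mu_j\xi_j(\arg(\kappa-y_j)-\theta)$. Now \ref{E:bounds} follows from \eqref{eq:arg}, integration along the segment $[0,y]$ and convexity. Finally, $\kappa(\ell+\log\tau;\tau y)=\tau\kappa(\ell;y)$, so $D\eta_\ell$ is invariant under this scaling. This gives \ref{E:scal}.
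\end{proof}

Let $s\in(0,1)$. We say that $P=(\eta,q)$ is a \emph{pair of order $s$} if
$$
P=P[w]:=\int_{\St_*}w(\ell)\,P_\ell\diff\ell\qquad\text{with $w$ measurable and } |w(\ell)|\le Ce^{sr}.
$$
Since $\int_\R e^{sr}\min(1,|y|e^{-r})\diff r=C|y|^s$, property \ref{E:bounds} and dominated convergence show that $P$ is a $C^1$ entropy pair with
\begin{equation}\label{eq:order}
|D\eta|\le C|y|^s,\qquad|\eta|\le C|y|^{1+s},\qquad|q|\le C|y|^{2+s}.
\end{equation}
Let $H_s$ be the entropy of $P[e^{sr}]$. By \ref{E:convex}, \ref{E:bounds} and \ref{E:scal}, it is positive away from $0$ and homogeneous of degree $1+s$. Hence
\begin{equation}\label{eq:Hs}
H_s(y)\ge c\,|y|^{1+s}.
\end{equation}

\subsection{Entropies carried by the gaps}

We write $B_\ell=(\beta(\ell;\cdot),\gamma(\ell;\cdot))$. For $\Psi\in C_c^\infty(\St)$, property \ref{E:deriv} and integration by parts in $r$ give
\begin{equation}\label{eq:BPsi}
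B[\Psi]:=\int_\St\Psi\,B_\ell\diff\ell=P[-\partial_r\Psi]+\int_\St\Psi\,\big(e^r\sin\theta,\tfrac12e^{2r}\sin2\theta\big)\diff\ell.
\end{equation}
The last term does not depend on $y$. For $\vartheta\in\Theta$ and a function $\phi$ on $\R$ we define
$$
P_{\vartheta,\phi}(y)=(\eta_{\vartheta,\phi},q_{\vartheta,\phi})(y)=\int_{J_\vartheta(y)}\phi(\Lambda_y(\lambda))\,(1,\lambda)\diff\lambda.
$$
We define $P_{I,\phi}$ in the same way, with $J_I$ in place of $J_\vartheta$. When $\phi(r)=e^{sr}$, we write $P_\vartheta^s$ for $P_{\vartheta,\phi}$.

\begin{lem}\label{lem:green}
For every $\Phi\in C_c^\infty(\St)$,
\begin{equation}\label{eq:green}
B[\Delta\Phi]=\sum_{\vartheta\in\Theta}P_{\vartheta,\,\Phi(\cdot+\ii\vartheta)}.
\end{equation}
Moreover, $P^s_\vartheta$ is a pair of order $s$ for every $s\in(0,1)$ and $\vartheta\in\Theta$.
\end{lem}

\begin{proof}
The function $\Phi\circ W_y$ is smooth on $\overline\HH$, as it vanishes near each $y_j$, and it has compact support. Let $h(k)$ be either $\IM k$ or $\frac12\IM k^2$. It is harmonic and vanishes on $\R$. Its vertical derivative at $\lambda\in\R$ is $1$ or $\lambda$, respectively. The substitution $\ell=W_y(k)$ and Green's formula give
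$$
\int_{\Omega_y}h(\kappa)\,\Delta\Phi\diff\ell=\int_\HH h\,\Delta(\Phi\circ W_y)=\int_\R\Phi(W_y(\lambda))\,\frac{\partial h}{\partial\IM k}(\lambda)\diff\lambda,
$$
which is \eqref{eq:green}.

Choose $\chi\in C_c^\infty(0,\pi)$ equal to $1$ at $\vartheta$ and to $0$ on $\Theta\setminus\{\vartheta\}$. Let $\phi\in C_c^\infty(\R)$ and $\Phi=\phi(r)\chi(\theta)$. The last term in \eqref{eq:BPsi} vanishes for $\Psi=\Delta\Phi$, because the two functions appearing there are harmonic. Hence
\begin{equation}\label{eq:gaprep}
P_{\vartheta,\phi}=B[\Delta(\phi\chi)]=P[-\partial_r\Delta(\phi\chi)].
\end{equation}
We apply this to $\phi(r)=e^{sr}\zeta(r/n)$, where $\zeta\in C_c^\infty(\R)$ equals $1$ near $0$. The functions $\partial_r\Delta(\phi\chi)$ are bounded by $Ce^{sr}$ uniformly in $n$. Dominated convergence gives $P_\vartheta^s=P[-se^{sr}(s^2\chi+\chi'')]$.
\end{proof}

The next lemma is the source of higher integrability.

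\begin{lem}\label{lem:coercive}
Let $0<s'<s<1$. There are real numbers $A_{\vartheta\vartheta'}$ such that
$$
\sum_{\vartheta,\vartheta'\in\Theta}A_{\vartheta\vartheta'}\,P^s_\vartheta\wedge P^{s'}_{\vartheta'}\ge|y|^{3+s+s'}\qquad\text{on }E.
$$
\end{lem}

\begin{proof}
By definition,
$$
P^s_\vartheta\wedge P^{s'}_{\vartheta'}=\int_{J_\vartheta}\int_{J_{\vartheta'}}(\lambda-\lambda')\,e^{s\Lambda_y(\lambda)+s'\Lambda_y(\lambda')}\diff\lambda'\diff\lambda.
$$
This function is positively homogeneous of degree $3+s+s'$, and it is continuous by Lemma \ref{lem:green}. Put
$$
\mathcal I_1=\sum_{\vartheta\neq\vartheta'}\sgn(\vartheta'-\vartheta)\,P^s_\vartheta\wedge P^{s'}_{\vartheta'},\qquad
\mathcal I_2=\sum_{\vartheta}\sgn\big(\tfrac\pi2-\vartheta\big)\,P^s_\vartheta\wedge P^{s'}_{\vartheta}.
$$
If $\vartheta<\vartheta'$, then $J_\vartheta$ lies to the right of $J_{\vartheta'}$. Thus $\mathcal I_1\ge0$, with strict inequality when the components of $y$ take at least three values.

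Suppose that they take exactly two values $y_-<y_+$. There is then a single gap $J_\vartheta=(y_-,y_+)$, and $m=\vartheta/\pi$ is the total weight of the value $y_+$. For $\lambda=y_-+(y_+-y_-)z$, the function $e^{s\Lambda_y}$ is proportional to $z^{s(1-m)}(1-z)^{sm}$. The mean of $z\in(0,1)$ with respect to this weight is
$$
\frac{1+s(1-m)}{2+s}=\frac12+\Big(\frac12-m\Big)\frac{s}{2+s}.
$$
The product $P^s_\vartheta\wedge P^{s'}_\vartheta$ is a positive multiple of the difference of these means for $s$ and $s'$. Since $s>s'$ and $m\ne\frac12$, we obtain $\mathcal I_2(y)>0$.

On the unit sphere of $E$, therefore, $\mathcal I_2$ is positive wherever $\mathcal I_1$ vanishes. By compactness, $\mathcal I_1+\delta\mathcal I_2$ is positive on the sphere for small $\delta>0$. A multiple of this function has the required property.
\end{proof}

\subsection{A priori estimates}

For regular data, \eqref{eq:Nvisc} has a unique global smooth solution, which is bounded together with its derivatives on each $[0,T]\times\R$. Indeed, $(\frac12|y|^2,\frac13\sum_j\mu_jy_j^3)$ is an entropy pair. The resulting energy identity, on $\R$ or on a period, bounds $y$ in $L^2(0,T;H^1)\subset L^2(0,T;L^\infty)$ for fixed $\eps$. As $F$ is quadratic, $\frac{\diff}{\diff t}\|y\|_{H^k}^2\le C\eps^{-1}\|y\|_{L^\infty}^2\|y\|_{H^k}^2$, so the local solution can be continued for all times.

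For such a solution and a pair $P=(\eta,q)$, we define the dissipation
$$
\mathcal D(P)=-\partial_t\eta(y)-\partial_xq(y)+\eps\,\partial_x^2\eta(y).
$$
By Proposition \ref{prop:convex}, $\mathcal D(P_\ell)=\eps\,D^2\eta_\ell(y)(\partial_xy,\partial_xy)\ge0$. Put
$$
d_s=\int_{\St_*}e^{sr}\,\mathcal D(P_\ell)\diff\ell.
$$
We test the identity for $\mathcal D(P_\ell)$ with a nonnegative $\psi\in C_c^\infty(\R)$ and integrate in $\ell$. Writing $Q_s$ for the flux of $H_s$, we obtain
\begin{equation}\label{eq:balance}
\int_\R\psi H_s(y(t))+\int_0^t\!\!\int_\R\psi\,d_s=\int_\R\psi H_s(y^0)+\int_0^t\!\!\int_\R\big(\psi'Q_s(y)+\eps\psi''H_s(y)\big).
\end{equation}
In particular, $d_s\in L^1_{\loc}([0,\infty)\times\R)$. By Fubini's theorem, $\mathcal D(P[w])=\int w\,\mathcal D(P_\ell)\diff\ell$, so
\begin{equation}\label{eq:dom}
|\mathcal D(P)|\le C\,d_s\qquad\text{for every pair $P$ of order $s$}.
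\end{equation}
By \ref{E:scal}, the quadratic form $\int e^{sr}D^2\eta_\ell(y)\diff\ell$ is homogeneous of degree $s-1$ in $y$. It is uniformly positive on $\{|y|=1\}$, as one sees from \ref{E:convex} by restricting the integral to a closed disc in $\St_*$. Hence
\begin{equation}\label{eq:lower}
d_s\ge c\,\eps\,|y|^{s-1}|\partial_xy|^2\qquad\text{where }y\neq0.
\end{equation}

\begin{proposition}\label{prop:apriori}
Let $p\in(1,2)$, $s=p-1$, $s'\in(0,s)$ and $\sigma=3+s+s'$. Let $y$ solve \eqref{eq:Nvisc} with regular data satisfying $\|y^0\|_{L^p_{\ul}}\le K$. Then for every $T>0$ and $z\in\R$,
\begin{equation}\label{eq:apriori}
\sup_{t\le T}\int_z^{z+1}|y|^p\diff x+\int_0^T\!\!\int_z^{z+1}\big(d_s+|y|^\sigma\big)\diff x\diff t\le C(K,T),
\end{equation}
with a constant independent of $\eps$ and $z$.
\end{proposition}

\begin{proof}
For $\tau\in[0,1]$ we set
\begin{align*}
Z(\tau)&=\sup_z\int_0^\tau\!\!\int_z^{z+1}|y|^\sigma,\\
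M(\tau)&=1+\sup_z\Big(\sup_{t\le\tau}\int_z^{z+1}|y|^p+\int_0^\tau\!\!\int_z^{z+1}\big(d_s+d_{s'}+|y|^{p+1}\big)\Big).
\end{align*}
Given $z$, let $V=(z-1,z+2)$. Let $\psi\in C_c^\infty(V)$ be a translate of a fixed nonnegative cutoff, equal to $1$ on $[z,z+1]$.

\step{Step 1. Estimate of $M$ in terms of $Z$.} We use \eqref{eq:balance} for $s$ and $s'$, together with \eqref{eq:order} and \eqref{eq:Hs}. The last integrand in \eqref{eq:balance} is at most $C(1+|y|^{p+1})$. With $\alpha=(p+1)/\sigma<1$, H\"older's inequality gives
\begin{equation}\label{eq:MZ}
M(\tau)\le C\big(1+K^p+\tau^{1-\alpha}Z(\tau)^\alpha\big).
\end{equation}

\step{Step 2. The viscous terms.} Let $X(t)=\int_V(|y|^s+|y|^{s'})\,|\partial_xy|\diff x$ and $M=M(\tau)$. By the Cauchy--Schwarz inequality and \eqref{eq:lower}, $\eps X(t)^2\le CM\int_V(d_s+d_{s'})\diff x$ for $t\le\tau$. Since $\eps,\tau\le1$, it follows that
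$$
\eps\int_0^\tau X^2\diff t\le CM^2,\qquad \eps\int_0^\tau X\diff t\le CM.
$$
Moreover, $\sup_V|y(t)|^p\le C(M+X(t))$, by the embedding of $W^{1,1}(V)$ into $L^\infty(V)$. Let $P=(\eta,q)$ and $\widetilde P=(\widetilde\eta,\widetilde q)$ be pairs of orders $s$ and $s'$, evaluated along $y$. From \eqref{eq:order} we deduce
\begin{equation}\label{eq:visc}
\begin{split}
\eps\int_0^\tau\!\!\int_V\big(|\partial_x\eta|+|\partial_x\widetilde\eta|\big)&\le CM,\\
\eps\int_0^\tau\!\!\int_V\big(|\widetilde\eta\,\partial_x\eta|+|\eta\,\partial_x\widetilde\eta|\big)&\le C\eps\int_0^\tau(M+X)X\diff t\le CM^2.
\end{split}
\end{equation}

\step{Step 3. Estimate of $Z$ in terms of $M$.} We use the interaction functional of Varadhan and Tartar; see \cite{GP} for its use in scalar conservation laws. Put
$$
\rho=\psi\eta,\qquad f=\psi\,(q-\eps\partial_x\eta),\qquad h=\psi'(q-\eps\partial_x\eta)-\psi\,\mathcal D(P),
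$$
so that $\partial_t\rho+\partial_xf=h$. Define $\widetilde\rho,\widetilde f,\widetilde h$ from $\widetilde P$ in the same way. By \eqref{eq:order}, \eqref{eq:dom} and \eqref{eq:visc}, the norms of $\rho,\widetilde\rho$ in $L^\infty(0,\tau;L^1(\R))$ and of $h,\widetilde h$ in $L^1((0,\tau)\times\R)$ are at most $CM$. Here $\rho$ is $C^1$, $f$ is continuous and $\partial_xf=h-\partial_t\rho$ is integrable, and likewise for $\widetilde\rho,\widetilde f$. Thus for a.e. $t$,
\begin{multline*}
\frac{\diff}{\diff t}\iint_{x<x'}\rho(x)\widetilde\rho(x')\diff x\diff x'\\
=-\int_\R(f\widetilde\rho-\rho\widetilde f)\diff x+\iint_{x<x'}\big(h(x)\widetilde\rho(x')+\rho(x)\widetilde h(x')\big)\diff x\diff x'.
\end{multline*}
Since $f\widetilde\rho-\rho\widetilde f=\psi^2\big(P\wedge\widetilde P-\eps\widetilde\eta\,\partial_x\eta+\eps\eta\,\partial_x\widetilde\eta\big)$, integration in time and \eqref{eq:visc} yield
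$$
\Big|\int_0^\tau\!\!\int_\R\psi^2\,P\wedge\widetilde P\diff x\diff t\Big|\le CM^2.
$$
We take $P=P_\vartheta^s$ and $\widetilde P=P_{\vartheta'}^{s'}$, and sum with the coefficients of Lemma \ref{lem:coercive}. This gives $Z(\tau)\le CM(\tau)^2$.

\step{Step 4. A bound for short times.} By Steps 1 and 3,
$$
Z(\tau)\le C_1\big(1+K^p+\tau^{1-\alpha}Z(\tau)^\alpha\big)^2.
$$
Let $Z_*=C_1(2+K^p)^2$, and choose $\tau_0\in(0,1]$ with $\tau_0^{1-\alpha}(2Z_*)^\alpha\le1$. For $\tau\le\tau_0$, the inequality $Z(\tau)\le2Z_*$ implies $Z(\tau)\le Z_*$. The function $Z$ is continuous because $y$ is bounded, and $Z(0)=0$. Hence $Z(\tau_0)\le Z_*$. Together with \eqref{eq:MZ}, this proves \eqref{eq:apriori} for $T=\tau_0$. Note that $\tau_0$ depends on $K$ but not on $\eps$.

\step{Step 5. Arbitrary times.} Take an integer $n\ge T/\tau_0$. The function $y(nt,nx)$ solves \eqref{eq:Nvisc} with viscosity $\eps/n$. Its initial condition is regular and satisfies
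$$
\int_z^{z+1}|y^0(nx)|^p\diff x=\frac1n\int_{nz}^{nz+n}|y^0|^p\diff x\le K^p.
$$
Step 4 applies to it with the same $\tau_0$. In the original variables, this is \eqref{eq:apriori} on $[0,n\tau_0]$ with a constant depending on $K$ and $n$.
\end{proof}

\section{Young measures and compensated compactness}\label{sec:YM}

From now on $\{y_n\}$ is the sequence from Theorem \ref{thm:N}, $s=p-1$, and $\Pi=(0,\infty)\times\R$.

\subsection{Young measures and the Div-Curl Lemma}

By Proposition \ref{prop:apriori}, $\{y_n\}$ is bounded in $L^\sigma_{\loc}(\overline\Pi)$ for some $\sigma>3$. The fundamental theorem on Young measures \cite{Ba} gives a subsequence and probability measures $\nu_{t,x}$ on $E$, with finite third moment, such that
$$
f(y_n)\rightharpoonup\int_Ef\diff\nu_{t,x}\quad\text{weakly in }L^1_{\loc}(\overline\Pi)
$$
for every continuous $f$ of at most cubic growth. When a measure $\nu$ on $E$ is fixed, we write $\overline f=\int_Ef\diff\nu$. We need two classical results.

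\begin{lem}[\cite{Mu81,DCL}]\label{lem:murat}
A sequence which is bounded in $W^{-1,3}_{\loc}(\Pi)$ and precompact in $W^{-1,3/2}_{\loc}(\Pi)$ is precompact in $H^{-1}_{\loc}(\Pi)$.
\end{lem}

\begin{thm}[Div-Curl Lemma \cite{Mu78,Ta}]\label{thm:divcurl}
Let $V_n\rightharpoonup V$ and $\widetilde V_n\rightharpoonup\widetilde V$ weakly in $L^2_{\loc}(\Pi;\R^2)$. If the space-time divergences of $V_n$ and $\widetilde V_n$ are precompact in $H^{-1}_{\loc}(\Pi)$, then $V_n\wedge\widetilde V_n\to V\wedge\widetilde V$ in the sense of distributions.
\end{thm}

\subsection{The commutation relation}

Let $\mathcal C_I=\{y\in E:J_I(y)\ne\emptyset\}$. This is an open cone, and
\begin{equation}\label{eq:split}
P_{I,\phi}=\mathbf 1_{\mathcal C_I}\,P_{\theta_I,\phi},\qquad P_{\vartheta,\phi}=\sum_{I:\,\theta_I=\vartheta}P_{I,\phi}.
\end{equation}

\begin{proposition}\label{prop:comm}
For a.e. $(t,x)$, the measure $\nu=\nu_{t,x}$ satisfies
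\begin{equation}\label{eq:comm}
\overline{P\wedge\widetilde P}=\overline P\wedge\overline{\widetilde P}
\end{equation}
whenever each of $P$ and $\widetilde P$ is one of the pairs $B_\ell$, $P_{\vartheta,\phi}$, $P_{I,\phi}$, with $\ell\in\St$ and $\phi\in C_c^\infty(\R)$.
\end{proposition}

\begin{proof}
\step{Step 1. Bounds on the pairs.} We claim that if $P=(\eta,q)$ is $B[\Psi]$ with $\Psi\in C_c^\infty(\St)$, or $P_{I,\phi}$ with $\phi\in C_c^\infty(\R)$, then $P$ is $C^1$ and
\begin{equation}\label{eq:good}
|\eta|+|D\eta|\le C,\qquad|q|\le C(1+|y|),\qquad|\mathcal D(P)|\le C\,d_s.
\end{equation}
For $B[\Psi]$ this follows from \eqref{eq:bounds}, \eqref{eq:BPsi}, \ref{E:bounds} and \eqref{eq:dom}. By \eqref{eq:gaprep}, it then holds for $P_{\vartheta,\phi}$. The pair $P_{I,\phi}$ coincides with $P_{\theta_I,\phi}$ on the open set $\mathcal C_I$, and it vanishes in a neighbourhood of every point outside $\mathcal C_I$. Indeed, near such a point $y$ is bounded and $J_I(y)$ is empty or short, so $\Lambda_y<\min\supp\phi$ on $J_I(y)$. All assertions in \eqref{eq:good} are local, so they hold for $P_{I,\phi}$ as well.

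\step{Step 2. Compactness in $H^{-1}_{\loc}$.} We have $\partial_xy_n=0$ a.e. on $\{y_n=0\}$. Hence \eqref{eq:lower} gives
$$
\eps_n|\partial_xy_n|\le C\sqrt{\eps_n}\;d_s^{1/2}\,|y_n|^{(1-s)/2}\quad\text{a.e.},
$$
where $d_s$ is computed along $y_n$. By Proposition \ref{prop:apriori}, the last two factors are bounded in $L^2_{\loc}$ and $L^6_{\loc}$. Thus $\eps_n\partial_xy_n\to0$ in $L^{3/2}_{\loc}$. For $P$ as in Step 1, we write
$$
\partial_t\eta(y_n)+\partial_xq(y_n)=\partial_x\big(\eps_nD\eta(y_n)\,\partial_xy_n\big)-\mathcal D(P).
$$
The first term on the right tends to $0$ in $W^{-1,3/2}_{\loc}$. The second is bounded in $L^1_{\loc}$, which embeds compactly into $W^{-1,3/2}_{\loc}$ in two dimensions. The left-hand side is bounded in $W^{-1,3}_{\loc}$ by \eqref{eq:good}. By Lemma \ref{lem:murat}, it is precompact in $H^{-1}_{\loc}(\Pi)$.

\step{Step 3. Conclusion.} For any two pairs from Step 1, Theorem \ref{thm:divcurl} gives \eqref{eq:comm} a.e. We choose countable families of functions $\Psi$ and $\phi$ which approximate every such function uniformly, with supports in a fixed compact set. Outside a single null set, \eqref{eq:comm} holds for these families. It then holds for all $\Psi$ and $\phi$ by dominated convergence, since $\nu$ has a finite third moment. Letting $\Psi$ tend to the Dirac mass at $\ell$, and using the continuity and the bounds from Lemma \ref{lem:map}, we may replace $B[\Psi]$ by $B_\ell$. The pairs $P_{\vartheta,\phi}$ are covered by \eqref{eq:split}.
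\end{proof}

\section{The support of $\nu_{t,x}$ and the proofs of the main results}\label{sec:supp}

\subsection{An analytic continuation lemma}

Both steps of the reduction rest on the following fact, which takes the place of genuine nonlinearity.

\begin{lem}\label{lem:cont}
Let $\nu$ be a probability measure on $E$ with finite second moment. Let $\vartheta\in\Theta$, $c_*\in\R$, and let $r_0<r_1$ be real numbers. The following two conditions cannot hold together:
\begin{enumerate}[label=(\roman*)]
\item $\overline{q_{\vartheta,\phi}}=c_*\,\overline{\eta_{\vartheta,\phi}}$ for all $\phi\in C_c^\infty(r_0,\infty)$,
\item $\overline\gamma(r+\ii\vartheta)=c_*\,\overline\beta(r+\ii\vartheta)$ for all $r\in(r_0,r_1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that both hold. The function $h=\overline\gamma-c_*\overline\beta$ is continuous on $\St$ by Lemma \ref{lem:map}. Choose $\delta>0$ so that $(\vartheta-\delta,\vartheta+\delta)$ lies in $(0,\pi)$ and contains no other point of $\Theta$. Put
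$$
\mathcal U=\{r+\ii\theta:\ r>r_0,\ |\theta-\vartheta|<\delta\}.
$$
By \eqref{eq:green} and (i), $\int h\,\Delta\Phi\diff\ell=0$ for all $\Phi\in C_c^\infty(\mathcal U)$. By Weyl's lemma, $h$ is harmonic in $\mathcal U$. The function $r\mapsto h(r+\ii\vartheta)$ is therefore real analytic on $(r_0,\infty)$, and by (ii) it vanishes identically. On the other hand, \eqref{eq:asympt} gives
$$
\lim_{r\to\infty}e^{-2r}h(r+\ii\vartheta)=\tfrac12\sin2\vartheta.
$$
This is not zero, since $\vartheta\in(0,\pi)$ and $\vartheta\neq\frac\pi2$.
\end{proof}

In the next two subsections, $\nu$ is a probability measure on $E$ with finite third moment which satisfies \eqref{eq:comm} for all pairs listed in Proposition \ref{prop:comm}.

\subsection{The conformal map does not oscillate}

\begin{proposition}\label{prop:W}
There is $y^*\in E$ such that $W_y=W_{y^*}$ for $\nu$-a.e. $y$.
\end{proposition}

\begin{proof}
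\step{Step 1. The tips of the slits are constant.} Fix $\vartheta\in\Theta$. Let $r\in\R$ and $\phi\in C_c^\infty(r,\infty)$. If $R_\vartheta(y)\ge r$, then $B_{r+\ii\vartheta}(y)=0$. If $R_\vartheta(y)<r$, then $P_{\vartheta,\phi}(y)=0$. The wedge product of these two pairs thus vanishes on $E$, and \eqref{eq:comm} becomes
\begin{equation}\label{eq:ew}
\overline\gamma(r+\ii\vartheta)\,\overline{\eta_{\vartheta,\phi}}=\overline\beta(r+\ii\vartheta)\,\overline{q_{\vartheta,\phi}}.
\end{equation}
Suppose that $R_\vartheta$, as a function with values in $[-\infty,\infty)$, is not $\nu$-a.e. constant. Then there are real numbers $r_0<r_1<r_2$ with
$$
\nu(R_\vartheta<r_0)>0,\qquad\nu(R_\vartheta>r_2)>0.
$$
The first inequality gives $\overline\beta(r_0+\ii\vartheta)>0$. Hence \eqref{eq:ew} with $r=r_0$ yields condition (i) of Lemma \ref{lem:cont}, with $c_*=\overline\gamma(r_0+\ii\vartheta)/\overline\beta(r_0+\ii\vartheta)$.

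Now take a nonzero $\phi\ge0$ in $C_c^\infty(r_1,r_2)$. If $R_\vartheta(y)>r_2$, then $\Lambda_y$ takes all values in $(r_1,r_2)$ on $J_\vartheta(y)$, so $\eta_{\vartheta,\phi}(y)>0$. Therefore $\overline{\eta_{\vartheta,\phi}}>0$. Inserting (i) into \eqref{eq:ew} for $r\in(r_0,r_1)$, we obtain condition (ii). This contradicts Lemma \ref{lem:cont}.

\step{Step 2. The domain determines the map.} By Step 1, there is $y^*$ such that $\Omega_y=\Omega_{y^*}$ for $\nu$-a.e. $y$. For such $y$, the map $f=W_{y^*}^{-1}\circ W_y$ is a conformal automorphism of $\HH$, hence a M\"obius transformation. Since $\sum_j\mu_jy_j=0$, we have
$$
e^{W_y(k)}=k+O(1/|k|)\qquad\text{as }k\to\infty,
$$
and the same holds for $y^*$. It follows that $f(k)\to\infty$, and then that $f(k)-k\to0$, as $k\to\infty$. Thus $f$ is the identity.
\end{proof}

\subsection{The support of $\nu$ is a single point}

The map $W_y$ determines the measure $\sum_j\mu_j\delta_{y_j}$. It need not determine $y$, because different sets of indices may have the same weight. This happens for instance for \eqref{eq:cB}.

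\begin{proposition}\label{prop:dirac}
The measure $\nu$ is a Dirac mass.
\end{proposition}

\begin{proof}
The function $\Lambda_y$ and the intervals $J_\vartheta(y)$ are determined by the boundary values of $W_y$. By Proposition \ref{prop:W} and \eqref{eq:split}, for $\nu$-a.e. $y$ we therefore have
$$
P_{I,\phi}(y)=\mathbf 1_{\mathcal C_I}(y)\,P_{\vartheta,\phi}(y^*),\qquad\vartheta=\theta_I.
$$
Relation \eqref{eq:comm} for $P_{I,\phi}$ and $P_{I,\widetilde\phi}$ reads
\begin{equation}\label{eq:swap}
\nu(\mathcal C_I)\big(1-\nu(\mathcal C_I)\big)\,P_{\vartheta,\phi}(y^*)\wedge P_{\vartheta,\widetilde\phi}(y^*)=0.
\end{equation}
Suppose that $0<\nu(\mathcal C_I)<1$. Then $J_\vartheta(y^*)\neq\emptyset$, and we can fix $\widetilde\phi$ with $\eta_{\vartheta,\widetilde\phi}(y^*)>0$. By \eqref{eq:swap}, there is $c_*$ such that $q_{\vartheta,\phi}(y^*)=c_*\,\eta_{\vartheta,\phi}(y^*)$ for all $\phi\in C_c^\infty(\R)$. Thus the measure $\delta_{y^*}$ satisfies condition (i) of Lemma \ref{lem:cont} for any $r_0$. It also satisfies (ii) with $r_1=R_\vartheta(y^*)$ and $r_0=r_1-1$, because $\beta$ and $\gamma$ vanish on the slit. This is a contradiction.

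Hence $\nu(\mathcal C_I)\in\{0,1\}$ for every $I$. Consequently, there is a set of full measure in which any two states $y,y'$ satisfy $W_y=W_{y'}$ and $J_I(y)=J_I(y')$ for all $I$. For such states,
$$
\{j:y_j>\lambda\}=\{j:y'_j>\lambda\}
$$
for all but finitely many $\lambda$. Indeed, this set equals $I$ on $J_I$, and it is empty or full exactly where $\IM W_y(\lambda)$ is $0$ or $\pi$. We conclude that $y=y'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:N}}

By Propositions \ref{prop:comm} and \ref{prop:dirac}, $\nu_{t,x}=\delta_{y(t,x)}$ a.e. for some function $y$. Then $y_n\rightharpoonup y$ and $|y_n|^2\rightharpoonup|y|^2$, so $y_n\to y$ in $L^2_{\loc}(\overline\Pi)$, and a.e. along a further subsequence. The exponent $3+s+s'$ in Proposition \ref{prop:apriori} can be taken arbitrarily close to $2p+1$. By interpolation, $y_n\to y$ in $L^\sigma_{\loc}(\overline\Pi)$ for all $\sigma<2p+1$. The bound in $L^\infty(0,T;L^p_{\ul})$ follows from \eqref{eq:apriori} and Fatou's lemma.

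Assume now that $y_n^0\to y^0$ in $L^1_{\loc}$, and let $(\eta,q)$ and $\varphi$ be as in Definition \ref{def}. By the convexity of $\eta$,
$$
\int_0^\infty\!\!\int_\R\big(\eta(y_n)(\partial_t\varphi+\eps_n\partial_x^2\varphi)+q(y_n)\,\partial_x\varphi\big)\diff x\diff t+\int_\R\eta(y_n^0)\,\varphi(0,x)\diff x\ge0.
$$
The functions $\eta$ and $q$ have at most cubic growth, and $y_n\to y$ in $L^3_{\loc}(\overline\Pi)$ because $2p+1>3$. Hence the first integral converges. The second is either zero or converges because $\eta$ is Lipschitz. This proves \eqref{eq:entropy}. \qed

\subsection{Proof of Theorem \ref{thm:main}}

It remains to bring \eqref{eq:SS} to the form \eqref{eq:N}.

\begin{lem}\label{lem:normal}
Let $a<1+b^2$ and $a\ne\frac34b^2$. There are weights $\mu_1,\mu_2,\mu_3$ satisfying Assumption \ref{ass} and a linear isomorphism $Y:\R^2\to E$ such that $Y(G(U))=F(Y(U))$ for all $U\in\R^2$.
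\end{lem}

\begin{proof}
Let $g=\sqrt{1+b^2-a}$. The matrix $DG(U)$ is symmetric and linear in $U$. Consider the symmetric matrix
$$
\begin{pmatrix}0&g\,U^{T}\\ g\,U&DG(U)\end{pmatrix}=uM_1+vM_2,\quad
M_1=\begin{pmatrix}0&g&0\\g&a&b\\0&b&1\end{pmatrix},\quad
M_2=\begin{pmatrix}0&0&g\\0&b&1\\g&1&0\end{pmatrix}.
$$
The product
$$
M_1M_2=\begin{pmatrix}0&gb&g\\gb&ab+b&g^2+a\\g&1+b^2&b\end{pmatrix}
$$
is symmetric by the choice of $g$. Thus $M_1$ and $M_2$ commute and have a common orthonormal eigenbasis $(c_j,n_j)\in\R\times\R^2$, $j=1,2,3$. The corresponding eigenvalues $Y_j(U)$ of $uM_1+vM_2$ are linear in $U$, and
\begin{equation}\label{eq:eig}
g\,U\cdot n_j=Y_j(U)\,c_j,\qquad g\,c_jU+DG(U)\,n_j=Y_j(U)\,n_j.
\end{equation}
If $c_j=0$, the first identity would force $n_j=0$. Hence $\mu_j:=c_j^2>0$. The upper left entries of the powers $0$, $1$ and $2$ of $uM_1+vM_2$ give
$$
\sum_j\mu_j=1,\qquad\sum_j\mu_jY_j(U)=0,\qquad\sum_j\mu_jY_j(U)^2=g^2(u^2+v^2).
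$$
So $Y=(Y_1,Y_2,Y_3)$ is an isomorphism onto $E$. We take the scalar product of the second identity in \eqref{eq:eig} with $gU/c_j$. Using $DG(U)U=2G(U)$, and the first identity at $U$ and at $G(U)$, we obtain
$$
g^2(u^2+v^2)+2\,Y_j(G(U))=Y_j(U)^2.
$$
This is $Y(G(U))=F(Y(U))$.

Finally, suppose that $\mu(I)=\frac12$ for some $I$. The vector with entries $1$ on $I$ and $-1$ elsewhere belongs to $E$ and is a zero of $F$. Thus $G(U)=0$ for some $U\ne0$, that is,
$$
au^2+2b\,uv+v^2=0,\qquad u\,(bu+2v)=0.
$$
Here $u\ne0$, since otherwise $v=0$ too. Hence $v=-\frac12bu$, and the first equation gives $a=\frac34b^2$, which is excluded.
\end{proof}

The map $Y$ takes solutions of \eqref{eq:SSvisc} to solutions of \eqref{eq:Nvisc}, and it identifies the convex entropies of the two systems. Every $U^0\in L^p_{\ul}$ is an $L^1_{\loc}$ limit of smooth compactly supported functions bounded in $L^p_{\ul}$, by truncation and mollification. Theorem \ref{thm:main} now follows from Theorem \ref{thm:N}. \qed

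\subsection{Proof of Corollary \ref{cor}}

Let $y_n\to y$ be the approximating solutions. They are $1$-periodic and have mean $m$ at all times. By the energy identity, $\|y_n(t)-m\|_{L^2(0,1)}$ is nonincreasing. Hence $D(t)=\|y(t)-m\|^2_{L^2(0,1)}$ is nonincreasing outside a null set.

For each integer $k\ge1$ we choose $n_k\ge k$ so large that $z_k(t,x)=y_{n_k}(kt,kx)$ differs from $y(kt,kx)$ by at most $1/k$ in $L^2((0,1)^2)$. The functions $z_k$ solve \eqref{eq:Nvisc} with viscosity $\eps_{n_k}/k$, and their data are regular and bounded in $L^2_{\ul}$. They have period $1/k$ and mean $m$, so they converge weakly to $m$. By Theorem \ref{thm:N}, the convergence is strong in $L^2((0,1)^2)$. Therefore
$$
\frac1k\int_0^kD(t)\diff t=\int_0^1\!\!\int_0^1|y(kt,kx)-m|^2\diff x\diff t\to0,
$$
and the monotonicity of $D$ gives the claim. The statement for \eqref{eq:SS} follows from Lemma \ref{lem:normal}. \qed

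\begin{thebibliography}{99}

\bibitem{Ba} J.~M. Ball. A version of the fundamental theorem for Young measures. In \emph{PDEs and Continuum Models of Phase Transitions}, Lecture Notes in Phys. 344, pages 207--215. Springer, 1989.

\bibitem{CF} G.-Q. Chen and H.~Frid. Decay of entropy solutions of nonlinear conservation laws. \emph{Arch. Ration. Mech. Anal.}, 146:95--127, 1999.

\bibitem{CK1} G.-Q. Chen and P.~T. Kan. Hyperbolic conservation laws with umbilic degeneracy I. \emph{Arch. Ration. Mech. Anal.}, 130:231--276, 1995.

\bibitem{CK2} G.-Q. Chen and P.~T. Kan. Hyperbolic conservation laws with umbilic degeneracy (II). \emph{Arch. Ration. Mech. Anal.}, 160:325--354, 2001.

\bibitem{CCS} K.~N. Chueh, C.~C. Conley, and J.~A. Smoller. Positively invariant regions for systems of nonlinear diffusion equations. \emph{Indiana Univ. Math. J.}, 26:373--392, 1977.

\bibitem{DCL} X.~Ding, G.-Q. Chen, and P.~Luo. Convergence of the fractional step Lax--Friedrichs scheme and Godunov scheme for the isentropic system of gas dynamics. \emph{Comm. Math. Phys.}, 121:63--84, 1989.

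\bibitem{DiP} R.~J. DiPerna. Convergence of approximate solutions to conservation laws. \emph{Arch. Ration. Mech. Anal.}, 82:27--70, 1983.

\bibitem{DN} W.~Doma\'nski and A.~N. Norris. Degenerate weakly nonlinear elastic plane waves. arXiv:0812.3448, 2008.

\bibitem{FS} H.~Frid and M.~M. Santos. Nonstrictly hyperbolic systems of conservation laws of the conjugate type. \emph{Comm. Partial Differential Equations}, 19:27--59, 1994.

\bibitem{GLR} J.~Gibbons, P.~Lorenzoni, and A.~Raimondo. Hamiltonian structure of reductions of the Benney system. arXiv:0802.1984, 2008.

\bibitem{GT} J.~Gibbons and S.~P. Tsarev. Conformal maps and reductions of the Benney equations. \emph{Phys. Lett. A}, 258:263--271, 1999.

\bibitem{GP} F.~Golse and B.~Perthame. Optimal regularizing effect for scalar conservation laws. \emph{Rev. Mat. Iberoam.}, 29:1477--1504, 2013.

\bibitem{IMPT} E.~Isaacson, D.~Marchesin, B.~Plohr, and B.~Temple. The Riemann problem near a hyperbolic singularity: the classification of solutions of quadratic Riemann problems I. \emph{SIAM J. Appl. Math.}, 48(5), 1988.

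\bibitem{IT} E.~Isaacson and B.~Temple. The Riemann problem near a hyperbolic singularity II, III. \emph{SIAM J. Appl. Math.}, 48(6), 1988.

\bibitem{Kan} P.~T. Kan. \emph{On the Cauchy problem of a $2\times2$ system of non-strictly hyperbolic conservation laws}. PhD thesis, New York University, 1989.

\bibitem{Lu} Y.~Lu. \emph{Hyperbolic Conservation Laws and the Compensated Compactness Method}. Chapman and Hall/CRC, 2002.

\bibitem{Mu78} F.~Murat. Compacit\'e par compensation. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 5:489--507, 1978.

\bibitem{Mu81} F.~Murat. L'injection du c\^one positif de $H^{-1}$ dans $W^{-1,q}$ est compacte pour tout $q<2$. \emph{J. Math. Pures Appl.}, 60:309--322, 1981.

\bibitem{Roy} D.~Roy, A.~Dhar, K.~Khanin, M.~Kulkarni, and H.~Spohn. Universality in coupled stochastic Burgers systems with degenerate flux Jacobian. arXiv:2401.06399, 2024.

\bibitem{Ru} B.~Rubino. On the vanishing viscosity approximation to the Cauchy problem for a $2\times2$ system of conservation laws. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 10:627--656, 1993.

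\bibitem{SS} D.~G. Schaeffer and M.~Shearer. The classification of $2\times2$ systems of non-strictly hyperbolic conservation laws, with application to oil recovery (appendix with D.~Marchesin and P.~J. Paes-Leme). \emph{Comm. Pure Appl. Math.}, 40:141--178, 1987.

\bibitem{Se} D.~Serre. La compacit\'e par compensation pour les syst\`emes hyperboliques non lin\'eaires de deux \'equations \`a une dimension d'espace. \emph{J. Math. Pures Appl.}, 65:423--468, 1986.

\bibitem{SSMP} M.~Shearer, D.~G. Schaeffer, D.~Marchesin, and P.~J. Paes-Leme. Solution of the Riemann problem for a prototype $2\times2$ system of non-strictly hyperbolic conservation laws. \emph{Arch. Ration. Mech. Anal.}, 97:299--320, 1987.

\bibitem{Ta} L.~Tartar. Compensated compactness and applications to partial differential equations. In \emph{Nonlinear Analysis and Mechanics: Heriot-Watt Symposium, Vol. IV}, pages 136--212. Pitman, 1979.

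\bibitem{Zh} H.~Zhao. Global existence in $L^4(\R_+\times\R)$ for a nonstrictly hyperbolic conservation law. \emph{Quart. Appl. Math.}, 58:627--660, 2000.

\end{thebibliography}

\end{document}
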